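\documentclass{article}
\usepackage{amsmath,amssymb}

\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\H{{\bf H}}
\def\cH{{\cal H}}
\def\cA{{\cal A}}
\def\cP{{\cal P}}
\def\VF{V_{\rm Fermi}}
\def\Im{{\rm Im}\,}
\def\Tr{{\rm Tr}}
\def\qed{\hfill$\Box$\medskip}

\newtheorem{satz}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{korollar}[satz]{Corollary}

\title{A Reverse Minkowski Theorem for Unitary Vertex Operator Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the rank $c$ of a unitary strongly rational vertex operator
superalgebra $V$ bounds all of its weight spaces. With an absolute constant $C$,
one has $\dim V_n\le (C+Cc/n)^{4n}$ and
$\dim V_n\le\exp(2\pi\sqrt{cn/6}+Cc)$. Free fermions show that the first exponent
is optimal up to a factor $2$ and that the second has the correct leading term.
We also bound the structure constants of $V$ in terms of the weights alone,
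independently of $V$ and $c$. Both results hold for every conformal net, and
together they give a compactness theorem. The dimension bounds are analogous to
the reverse Minkowski theorem for integral lattices and imply it up to constants.
\end{abstract}

\section{Introduction}

Codes, lattices and vertex operator superalgebras (SVOAs) obey parallel theorems,
and the extreme case is often the simplest object: a sum of repetition codes, the
lattice $\Z^r$, a system of free fermions. H\"ohn \cite{Ho} proved that among the
self-dual unitary SVOAs of rank (central charge) $c$, the tensor power
$\VF^{\otimes 2c}$ of the free fermion has the longest shadow, and he bounded
$\dim V_1$ from below. We study a basic question about the same objects:
{\it how large can an SVOA of given rank be?}

A code of given length has boundedly many words. For integral lattices the answer
is the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS1,RS2}: in
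rank $r$ there are at most $2\binom{r+2k-2}{2k-1}$ vectors of norm $k$. These
facts depend on an ambient space of dimension $r$, which has no counterpart for
SVOAs. One can bound $\dim V_{1/2}$ by splitting off free fermions and $\dim V_1$
by Lie theory, and modular invariance gives further bounds in small rank
(cf.~\cite{HS}). In general it is not enough, even for self-dual $V$. In rank $72$
one may add any positive integer multiple of the $j$-function to the character.
This preserves modular invariance and the positivity of all Virasoro
multiplicities, and it makes $\dim V_2$ arbitrarily large. Henriques and Tener
\cite{HT2} recently showed that the character of every conformal net converges. We
know of no bound in the literature for $\dim V_2$ in terms of $c$ alone.

\smallskip
Let $V$ be a unitary SVOA of rank $c$ which is strongly rational or, more
generally, strongly local. (The definitions follow below.) We prove that
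$$
\dim V_n\le \Big(C\big(1+\frac cn\big)\Big)^{4n}
\qquad\hbox{and}\qquad
\dim V_n\le \exp\Big(2\pi\sqrt{\frac{cn}{6}}+Cc\Big)
$$
with an absolute constant $C$ (Theorem~\ref{thdim}). Nothing is assumed about the
number of irreducible modules. So no such theory is much larger than
$\VF^{\otimes 2c}$, and Cardy's formula is a uniform upper bound up to a factor
$e^{Cc}$. We also prove that for $a\in V_m$, $b\in V_n$ and $a_{(k)}b\in V_j$,
$$
\|a_{(k)}b\|\le C^{m+n+j}\,\|a\|\,\|b\|
$$
(Theorem~\ref{thope}), where $C$ does not even depend on $c$. In weight $1$ such
a bound comes from the integrality of the level of an affine algebra, and in
weight $2$ from the gap $c\ge\frac12$ of \cite{FQS}. It follows that the SVOAs
of bounded rank form a precompact family (Corollary~\ref{compact}).

The key step is Theorem~\ref{thkh}, which compares the Hilbert norm on $V_n$ with
an $L^1$-norm coming from bounded local operators. It resembles Khinchine's
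inequality for polynomials of degree $n$ in random signs, and its use of
analyticity recalls Pisier's work on $K$-convexity \cite{Pi}. The dimension bounds
follow by applying it to $V\otimes V$. The holomorphic family of functionals used
there comes from \cite{FJ,MTW}, and its link to modular theory from \cite{BDL}.

\medskip
We now fix the definitions and the facts we quote. All SVOAs are of CFT type with
vacuum $\Omega$ and differ from $\C\Omega$. A {\it unitary\/} SVOA has an invariant
scalar product, antilinear in the first variable, with $\|\Omega\|=1$, and an
associated antilinear involutive automorphism $\theta$. Its rank is at least
$\frac12$ \cite{FQS}. A unitary vertex operator algebra (VOA) is {\it strongly
local\/} if it satisfies polynomial energy bounds and the von Neumann algebras
$\cA(I)$ generated by its smeared vertex operators commute for disjoint intervals
$I\subset S^1$ \cite{CKLW}. This property passes to tensor products and unitary
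subalgebras. We call a unitary SVOA $V$ strongly local if the VOA
$(V\otimes V)_{(0)}$ is. There are two large classes of examples.
\begin{itemize}
\item Every strongly rational unitary VOA is strongly local \cite{OA}. Hence so is
every unitary SVOA with strongly rational even part, because then
$(V\otimes V)_{(0)}$ is a simple current extension of a strongly rational VOA and
is strongly rational \cite{Ya}. This includes all SVOAs considered in \cite{Ho}.
\item Every conformal net comes from a strongly local unitary VOA \cite{HT1,HT3}.
\end{itemize}

Let $V$ be a strongly local VOA with Hilbert space completion $\cH$. The
$\cA(I)$ form a conformal net. So Haag duality $\cA(I)'=\cA(I')$ holds, $\Omega$ is
cyclic and separating for $\cA(I)$, and the modular group of $\cA(I)$ is the group
of M\"obius dilations of $I$ (see \cite{CKLW}, Chapter~3). Moreover $r^{L_0}$ is of
trace class for $0\le r<1$ (\cite{HT2}, Theorem~B).

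We identify $\R\cup\{\infty\}$ with $S^1$ by $\kappa(w)=(w-i)/(1-iw)$, which maps
the upper half-plane $\H$ to the unit disc. For a quasi-primary vector $a$ of weight
$h$ put $a(t)=\kappa'(t)^hY(a,\kappa(t))$. Extend this linearly to $V$ by
$(L_{-1}a)(t)=a'(t)$. The axioms of a unitary VOA and their M\"obius invariance
(\cite{FHL}, \S5; \cite{CKLW}) take the following form. Here $a\in V_m$, $b\in V_n$
and $N=m+n$.
\begin{description}
\item{(F1)} One has $a(t)^*=(\theta a)(t)$. The unitary implementing
$t\mapsto\lambda t+\mu$ conjugates $a(t)$ to $\lambda^m a(\lambda t+\mu)$. An
element of $\cA(I)$ commutes with $a(t)$ for $t\notin\bar I$.
\item{(F2)} The distribution $a(t)\Omega$ is the boundary value of a holomorphic
function $a(w)\Omega$ on $\H$. For quasi-primary $a$ it equals
$\kappa'(w)^m e^{\kappa(w)L_{-1}}a$.
\item{(F3)} One has $(s-t)^N[a(s),b(t)]=0$, and $(s-t)^Na(s)b(t)\Omega$ is the
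boundary value of a holomorphic function on $\H\times\H$. Its expansion along the
diagonal is $\sum_{j\ge0}(w_1-w_2)^j(a_{(N-1-j)}b)(w_2)\Omega$.
\end{description}
Put $|a|=\|a(i)\Omega\|$. If $v$ is quasi-primary and $a=L_{-1}^kv\in V_m$ with
$m\geq1$, the two-point function gives $|a|^2=4^{-m}\binom{2m-1}{k}\|a\|^2$. Vectors
of this form coming from orthogonal $v$ are orthogonal for both norms. So for all
$a\in V_m$ and $w\in\H$,
\begin{equation}\label{norms}
2^{-m}\|a\|\le|a|=|\theta a|\le\|a\|,\qquad \|a(w)\Omega\|=(\Im w)^{-m}|a|.
\end{equation}

Finally let $M=\cA(\{|t|>1\}\cup\{\infty\})$ be the algebra of the upper semicircle,
so that $M'=\cA((-1,1))$. Let $\varphi(x)=\langle\Omega,x\Omega\rangle$, and let
$\Delta$ and $J$ be the modular operator and conjugation of $(M,\Omega)$. The
{\it natural cone\/} $\cP$ is the closure of $\Delta^{1/4}M_+\Omega$. It is
self-dual and invariant under $xJxJ$ for $x\in M$. Every normal positive functional
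$\rho$ on $M$ is the vector functional of some $\zeta\in\cP$, and
\begin{equation}\label{cone}
\|\zeta-\Omega\|^2\le\|\rho-\varphi\|
\end{equation}
(\cite{BR}, \S2.5.4). For $\xi\in\cH$ we define a normal functional on $M$ and a
norm by
$$
\ell_\xi(x)=\langle\Delta^{1/4}x^*\Omega,\xi\rangle,\qquad \|\xi\|_1=\|\ell_\xi\|.
$$
Since $\|\Delta^{1/4}x\Omega\|\le\|x\|$, we have $\|\xi\|_1\le\|\xi\|$.

\section{Boundedness results}

In the lemmas $V$ is a strongly local unitary VOA. All constants are absolute
and could be computed from the proofs.

For $x\in\cA(I)$ and $a\in V$ put
$$
G_x(a,w)=\begin{cases}\langle x^*\Omega,a(w)\Omega\rangle&\hbox{if }\Im w>0,\\
\langle(\theta a)(\bar w)\Omega,x\Omega\rangle&\hbox{if }\Im w<0.\end{cases}
$$
By (F1) the two boundary values agree outside $\bar I$. So $G_x(a,w)$ is
holomorphic on $\C\setminus\bar I$.

\begin{lemma}\label{onepoint}
For $x\in M$ and $a\in V$ one has $G_x(a,0)=\ell_a(x)$ and $Ja=\theta a$.
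\end{lemma}
{\bf Proof:} The unitary $\Delta^{is}$ implements
$$\lambda_s(w)=\frac{w\cosh\pi s+\sinh\pi s}{w\sinh\pi s+\cosh\pi s}.$$
For quasi-primary $a$ of weight $h$, real $s$ and $w\in\H$ we therefore have
$$\langle\Delta^{-is}x^*\Omega,a(w)\Omega\rangle=\lambda_s'(w)^h\,G_x(a,\lambda_s(w)).$$
Both sides continue analytically to the strip $-\frac14\le\Im s\le0$, since there
$\lambda_s(w)$ avoids the slit. As $\lambda_{-i/4}=\kappa$, (F2) gives
$\langle\Delta^{1/4}x^*\Omega,e^{zL_{-1}}a\rangle=G_x(a,z)$ for $|z|<1$. Comparing
Taylor coefficients proves the first claim for all of $V$.

From $J\Delta^{1/4}x\Omega=\Delta^{1/4}x^*\Omega$ we get
$\ell_{Ja}(x)=\overline{\ell_a(x^*)}=\overline{G_{x^*}(a,0)}=G_x(\theta a,0)
=\ell_{\theta a}(x)$. The second claim follows because $\Delta^{1/4}M\Omega$ is
dense. \qed

The next lemma is where locality and the integrality of the weights enter.
A matrix element of $x\in M$ extends to a holomorphic function on a whole disc,
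whose Taylor coefficients are given by the operator product.

\begin{lemma}\label{twopoint}
Let $a\in V_m$, $b\in V_n$ and $N=m+n$. Define $u_j\in V_j$ by
$$e^{-wL_{-1}}(2w)^NY(a,2w)\,b=\sum_{j\ge0}u_jw^j.$$
For $x\in M$ the series $f_x(w)=\sum_j\ell_{u_j}(x)w^j$ converges for $|w|<1$, and
\begin{align}
f_x(-it)&=(-2it)^N\langle(\theta a)(it)\Omega,\,x\,b(it)\Omega\rangle
&&\hbox{for }0<t<1,\label{axis}\\
|f_x(w)|&\le(16/3)^N\,\|x\|\,|a|\,|b|&&\hbox{for }|w|\le\tfrac12.\label{disc}
\end{align}
\end{lemma}
{\bf Proof:} Put
$$
g(w_1,w_2)=(w_1-w_2)^N\cdot\begin{cases}
\langle(\theta a)(\bar w_1)\Omega,\,x\,b(w_2)\Omega\rangle&\hbox{if }\Im w_1<0<\Im w_2,\\
\langle(\theta b)(\bar w_2)\Omega,\,x\,a(w_1)\Omega\rangle&\hbox{if }\Im w_2<0<\Im w_1.
\end{cases}
$$
By (F1) and (F3), both boundary values on the square $(-1,1)^2$ equal the
distribution $(s-t)^N\langle x^*\Omega,a(s)b(t)\Omega\rangle$. By the
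edge-of-the-wedge theorem, $g$ extends holomorphically to a neighbourhood of the
square. Hence $f(w)=g(w,-w)$ is holomorphic in the unit disc.

The function in (F3), paired with $x^*\Omega$, has the same boundary values on the
square, so it agrees with $g$ nearby. Thus near the origin
$$g(w_1,w_2)=\sum_{j\ge0}(w_1-w_2)^j\,G_x(a_{(N-1-j)}b,w_2).$$
Expanding in $w_2$ and using Lemma~\ref{onepoint} gives $f=f_x$, and (\ref{axis})
holds by definition.

Let $0<R<1$ and $w=Re^{i\phi}\notin\R$. By (\ref{norms}),
$$|f(w)|\le(2/|\sin\phi|)^N\,\|x\|\,|a|\,|b|.$$
On the other hand $|1-w^2/R^2|=2|\sin\phi|$. So $(1-w^2/R^2)^Nf(w)$ is bounded by
$4^N\|x\|\,|a|\,|b|$ on the circle $|w|=R$, and therefore inside it. Letting
$R\to1$ gives (\ref{disc}). \qed

\begin{satz}\label{thkh}
There is a constant $K\geq1$ such that for every strongly local unitary VOA $V$,
every $n$ and every $b\in V_n$ one has
$$\|b\|\le K^n\|b\|_1.$$
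\end{satz}
{\bf Proof:} The case $n=0$ is trivial. Let $n\ge1$, $|b|=1$ and $\delta=\|b\|_1$.
By (\ref{norms}) it suffices to prove $\delta\ge K_0^{-n}$ for a constant $K_0$, and
we may assume $\delta\le1$. Consider the unit vectors $\psi_t=t^n\,b(it)\Omega$ for
$\frac1{16}\le t\le\frac18$. We shall see that if $\delta$ is very small, then a
projection in $M$ separates many of these vectors from the vacuum, and that
Lemma~\ref{twopoint} forbids this.

\smallskip
{\it Step 1.} Let $y\in M'$ with $\|y\|\le1$. The function $G(w)=G_y(b,w)$ is
holomorphic outside $[-1,1]$ and satisfies $|G(w)|\le(\Im w)^{-n}$ on $\H$. For
$w\in[2,3]$ the translate $y'$ of $y$ by $-w$ lies in $M$. Hence
$|G(w)|=|\ell_b(y')|\le\delta$ by Lemma~\ref{onepoint}.

Let $D$ be the convex quadrilateral with vertices $2$, $3$, $i$ and $-1+i/32$. Its
interior contains the segment $i[\frac1{16},\frac18]$. Seen from the points of this
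segment, harmonic measure on $\partial D$ has uniformly bounded density and gives
the side $[2,3]$ mass at least some $\vartheta>0$. On the other three sides
$\log(1/\Im w)$ is integrable. Since $\log|G|$ is subharmonic, there is a constant
$C_1$ with
\begin{equation}\label{eta}
|\langle y^*\Omega,\psi_t\rangle|\le\eta:=C_1^n\delta^{\vartheta}
\qquad\hbox{for all such $y$ and $t$.}
\end{equation}

{\it Step 2.} Let $p=3n$ and $t_j=(p+j)/(16p)$ for $j=1,\dots,p$. Put
$\rho(x)=\sum_j\langle\psi_{t_j},x\psi_{t_j}\rangle$, and let $\zeta\in\cP$
represent $\rho$. The map $x\zeta\mapsto(x\psi_{t_j})_j$, extended by zero on
$(M\zeta)^\perp$, is a partial isometry $\cH\to\cH^p$ commuting with $M$. Its
components $y_j$ are contractions in $M'$, and $\zeta=\sum_jy_j^*\psi_{t_j}$. So
$\langle\Omega,\zeta\rangle\le p\eta$ by (\ref{eta}).

Let $e\in M$ be the support projection of the positive part of $\varphi-\rho$, so
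that $\|\varphi-\rho\|=(\varphi-\rho)(2e-1)$. Then (\ref{cone}) becomes
\begin{equation}\label{test}
\varphi(1-e)+\rho(e)\le\langle\Omega,\zeta\rangle\le p\eta.
\end{equation}

{\it Step 3.} Apply Lemma~\ref{twopoint} with $a=\theta b$. The function $f_1$ is
constant, and (\ref{axis}) shows that $u_0=(-4)^n\Omega$. Therefore
$F=(-4)^{-n}f_e$ satisfies
$$
F(0)=\varphi(e),\qquad F(-it)=\langle\psi_t,e\psi_t\rangle,\qquad
|F(w)|\le8^n\ \hbox{ for }|w|\le\tfrac12.
$$
We interpolate $F$ at the points $w_j=-it_j$:
$$
F(0)=\sum_{j=1}^p\gamma_jF(w_j)+\frac1{2\pi i}\oint_{|w|=1/2}\frac{F(w)}{w}
\prod_{j=1}^p\frac{w_j}{w_j-w}\,dw .
$$
The Lagrange coefficients satisfy
$$|\gamma_j|=\prod_{k\ne j}\frac{p+k}{|k-j|}\le\binom{2p}{p}\binom{p-1}{j-1}\le8^p,$$
and the last term is at most $8^n3^{-p}\le\frac12$ in absolute value. Hence
$\varphi(e)\le8^p\rho(e)+\frac12$. Together with (\ref{test}) this gives
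$8^pp\,\eta\ge\frac12$. Since $p=3n$ and $\eta=C_1^n\delta^\vartheta$, we obtain
$\delta\ge K_0^{-n}$. \qed

The first consequence is the bound on the structure constants.

\begin{satz}\label{thope}
There is a constant $C$ with the following property. Let $V$ be a strongly local
unitary SVOA of any rank, let $a\in V_m$ and $b\in V_n$, and let $j=m+n-k-1\geq 0$.
Then
$$\|a_{(k)}b\|\le C^{m+n+j}\,\|a\|\,\|b\|.$$
\end{satz}
{\bf Proof:} First let $V$ be a VOA. By (\ref{disc}), Cauchy's estimate and
Theorem~\ref{thkh}, the vectors $u_l$ of Lemma~\ref{twopoint} satisfy
$$\|u_l\|\le K^l\|u_l\|_1\le(2K)^l(16/3)^{m+n}\|a\|\,\|b\|.$$
By their definition, $2^ja_{(k)}b=\sum_{l=0}^jL_{-1}^l\,u_{j-l}/l!$. The operator
$L_{-1}^l/l!\colon V_{j-l}\to V_j$ has norm at most $2^j$. Indeed, if $v$ is
quasi-primary of weight $h$ and $h+s+l=j$, it multiplies the squared norm of
$L_{-1}^sv$ by $\binom{l+s}{l}\binom{2h+s+l-1}{l}\le4^j$. Hence
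$$\|a_{(k)}b\|\le(j+1)(2K)^j(16/3)^{m+n}\|a\|\,\|b\|.$$

For an SVOA apply this to $(V\otimes V)_{(0)}$, using
$$\langle d\otimes d,(a\otimes a)_{(2k+1)}(b\otimes b)\rangle
=\pm\langle d,a_{(k)}b\rangle^2\qquad(d\in V_j).$$
\qed

We turn to the dimensions. Choose orthonormal bases of the $V_n$ consisting of
$\theta$-fixed vectors $v$, and put
$$
\xi_n=\sum_v v\otimes v\in(V\otimes V)_{2n},\qquad
\Xi(z)=\sum_{n\ge0}(-z)^n\xi_n .
$$
Then $\|\xi_n\|^2=\dim V_n$. By the trace class property, $\Xi$ is a holomorphic
function on the unit disc with values in $\cH\otimes\cH$. The norm $\|\cdot\|_1$ and
the natural cone on this space refer to the VOA $V\otimes V$, that is, to the algebra
$M\bar\otimes M$.

\begin{lemma}\label{thermal}
For $0\le r<1$ the vector $\Xi(r)$ lies in the natural cone, and $\|\Xi(r)\|_1=1$.
\end{lemma}
{\bf Proof:} We may assume $r>0$. For $y\in M$ let $y_r\in M$ be its image under the
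dilation $t\mapsto t/r$. By (F1) and Lemma~\ref{onepoint} we have
$\ell_a(y_r)=r^n\ell_a(y)$ for $a\in V_n$. This says that
$\Delta^{1/4}y_r\Omega=r^{L_0}\Delta^{1/4}y\Omega$. The rotation $R=(-1)^{L_0}$
satisfies $RMR=M'$ and $R\Delta R=\Delta^{-1}$. As $Jv=v$ for the basis vectors, we
obtain for $x,y\in M$
$$
\ell_{\Xi(r)}(x\otimes y)
=\langle\Delta^{1/4}x^*\Omega,\,R\,r^{L_0}\Delta^{1/4}y\Omega\rangle
=\langle\Omega,\,x\,Ry_rR\,\Omega\rangle .
$$
The map $x\otimes y\mapsto x\,Ry_rR$ is a $*$-homomorphism on the algebraic tensor
product, so $\ell_{\Xi(r)}$ is a state there. It is normal, so by Kaplansky's density
theorem it is a state on $M\bar\otimes M$. Its norm is therefore $1$, and $\Xi(r)$
lies in the natural cone by self-duality. \qed

For $\beta>0$ put
$$
\Lambda(\beta)=\log\sum_n\dim V_n\,e^{-\beta n},\qquad E(\beta)=-\Lambda'(\beta).
$$
The Virasoro algebra enters through the following bound on the mean energy $E$. For
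strongly rational $V$ it is a familiar consequence of modular invariance. We derive
it from Lemma~\ref{thermal}, which needs no rationality.

\begin{lemma}\label{energy}
One has $\displaystyle E(\beta)\le\frac c{24}+\frac{\pi^2c}{6\beta^2}$.
\end{lemma}
{\bf Proof:} Let $\Xi=\Xi(e^{-\beta/2})$. For $x\in M$ the operator $xJxJ\otimes1$
preserves the natural cone, so $\langle\Xi,(xJxJ\otimes1)\Xi\rangle\ge0$.

Let $f$ be a smooth real function with compact support in $(0,\pi)$, and put
$\hat f(n)=\int f(s)e^{-ins}ds$. The smeared stress tensor $T(f)=\sum_n\hat f(n)L_n$
is essentially self-adjoint, and its closure is affiliated with $M$. Take for $x$ its
spectral truncations and pass to the limit, which is allowed because $\Xi$ is a
smooth vector. Since $JL_nJ=L_n$ by Lemma~\ref{onepoint}, we get
\begin{equation}\label{pos}
0\le\sum_n\hat f(n)^2X_n=\iint f(s)f(t)\,Q(s+t)\,ds\,dt,
\end{equation}
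where $X_n=e^{-\Lambda(\beta)}\Tr(e^{-\beta L_0}L_nL_{-n})$ and
$Q(s)=\sum_nX_ne^{-ins}$.

Put $E_0=E(\beta)-c/24$ and $\nu_m=2\pi m/\beta$. For $n\ne0$, the Virasoro relations
and the cyclicity of the trace give
$$
X_n=\frac{\frac c{12}n^3+2E_0n}{1-e^{-\beta n}}
=\Big(\frac c{12}n^3+2E_0n\Big)\Big(\frac12+\frac1{\beta n}
+\frac2\beta\sum_{m\ge1}\frac n{n^2+\nu_m^2}\Big).
$$
The sum over $m$ converges absolutely with polynomial growth in $n$, so $Q$ can be
computed termwise as a distribution. Polynomials in $n$ contribute distributions
supported at $s=0$. For $0<s<2\pi$ one has
$$\sum_n\frac{e^{-ins}}{n^2+\nu^2}=\frac{\pi\cosh\nu(s-\pi)}{\nu\sinh\pi\nu}.$$
Hence on $(0,2\pi)$
$$
Q(s)={\rm const}+\sum_{m\ge1}q_m\cosh\nu_m(s-\pi),\qquad
q_m=\frac{2\pi\nu_m}{\beta\sinh\pi\nu_m}\Big(\frac c{12}\nu_m^2-2E_0\Big).
$$

In (\ref{pos}) let $f$ tend to a linear combination of derivatives of positive
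order of the delta function at $\pi/2$. The constant drops out, and we find
$$\sum_{m\ge1}q_m\nu_m^2\big(P(\nu_m)^2+P(-\nu_m)^2\big)\ge0$$
for every real polynomial $P$. The measure
$\mu=\sum_m|q_m|\nu_m^2(\delta_{\nu_m}+\delta_{-\nu_m})$ has an exponential moment,
so the polynomials are dense in $L^2(\mu)$. Approximating the indicator function of
$\{\pm\nu_1\}$ gives $q_1\ge0$. This is the inequality $E_0\le c\nu_1^2/24$. \qed

\begin{satz}\label{thdim}
There is a constant $C$ such that every strongly local unitary SVOA $V$ of rank $c$
satisfies, for all $n>0$ and $\beta>0$:
\begin{description}
\item{i)} $\displaystyle\dim V_n\le\Big(C\big(1+\frac cn\big)\Big)^{4n}$.
\item{ii)} $\displaystyle\sum_m\dim V_m\,e^{-\beta m}\le
\exp\Big(\frac{\pi^2c}{6\beta}+Cc\Big)$.
\item{iii)} $\displaystyle\sum_{m\le n}\dim V_m\le
\exp\Big(2\pi\sqrt{\frac{cn}6}+Cc\Big)$.
\end{description}
\end{satz}
{\bf Proof:} First let $V$ be a VOA, and put $r=e^{-1/2}$. The function
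$\log\|\Xi(z)\|_1$ is subharmonic. It vanishes on $[0,r]$ by Lemma~\ref{thermal}. On
the circle $|z|=r$ it is at most $\log\|\Xi(z)\|=\frac12\Lambda(1)$. In the disc of
radius $r$ slit along $[0,r]$, the harmonic measure of the circle seen from $z$ is at
most $\frac4\pi\sqrt{|z|/r}$, as one sees by taking square roots. Therefore
$$\|\Xi(z)\|_1\le e^{\varepsilon\Lambda(1)}\qquad
\hbox{for $|z|=\varepsilon^2r$ and $0<\varepsilon<1$.}$$
Cauchy's estimate gives
$\|\xi_n\|_1\le(\varepsilon^2r)^{-n}e^{\varepsilon\Lambda(1)}$. Now apply
Theorem~\ref{thkh} to the vector $\xi_n$ of weight $2n$ in $V\otimes V$:
\begin{equation}\label{key}
\dim V_n=\|\xi_n\|^2\le K^{4n}\|\xi_n\|_1^2
\le\Big(\frac{eK^4}{\varepsilon^4}\Big)^n e^{2\varepsilon\Lambda(1)}.
\end{equation}

Take $\varepsilon=\frac14$ and $\beta_1=\log(512\,eK^4)$. Multiplying (\ref{key}) by
$e^{-\beta_1n}$ and summing over $n$ gives
$$\Lambda(\beta_1)\le\tfrac12\Lambda(1)+\log2 .$$
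On the other hand, by Lemma~\ref{energy},
$$\Lambda(1)-\Lambda(\beta_1)=\int_1^{\beta_1}E(\beta)\,d\beta
\le\Big(\frac{\beta_1}{24}+\frac{\pi^2}6\Big)c .$$
Since $\Lambda(1)$ is finite and $c\ge\frac12$, these two inequalities imply
\begin{equation}\label{free}
\Lambda(1)\le C_2\,c
\end{equation}
for a constant $C_2$.

Part i) follows from (\ref{key}) and (\ref{free}) with $\varepsilon=n/(n+c)$. For
$\beta\ge1$, part ii) follows from (\ref{free}) because $\Lambda$ is decreasing. For
$\beta<1$, integrate Lemma~\ref{energy} from $\beta$ to $1$. Part iii) follows from
ii) with $\beta=\pi\sqrt{c/(6n)}$.

If $V$ is an SVOA, then $W=(V\otimes V)_{(0)}$ has rank $2c$ and
$(\dim V_n)^2\le\dim W_{2n}$, which gives i). Let $Z_0$ and $Z_1$ be the
contributions of the even and the odd part of $V$ to the sum in ii). The
corresponding sum for $W$ is $Z_0^2+Z_1^2\ge\frac12(Z_0+Z_1)^2$. This gives ii) and
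iii) after enlarging $C$. \qed

For $V=\VF^{\otimes2c}$ one has $\dim V_n\ge\binom{2c}{2n}\ge(c/n)^{2n}$ when
$n\le c$, and $\log\dim V_n\sim2\pi\sqrt{cn/6}$ as $n\to\infty$. So the number $4$ in
i) cannot be replaced by anything below $2$, and the leading terms in ii) and iii) are
exact.

\smallskip
We say that a sequence of unitary SVOAs {\it converges\/} if the dimension of each
weight space is eventually constant and, in suitable orthonormal bases, the structure
constants, the matrices of $\theta$ and the coordinates of the vacuum and of the
Virasoro element converge.

\begin{korollar}\label{compact}
Every sequence of strongly local unitary SVOAs of bounded rank has a subsequence
which converges to a unitary SVOA.
\end{korollar}
{\bf Proof:} By Theorem~\ref{thdim} and a diagonal argument we may assume that the
dimension of each weight space is eventually constant. By Theorem~\ref{thope} each
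structure constant is bounded, and the Virasoro element has squared norm $c/2$. A
second diagonal argument gives convergence. On given homogeneous vectors, each axiom
of a unitary SVOA is a polynomial identity in finitely many of these numbers and their
conjugates, so it holds in the limit. \qed

Theorem~\ref{thope} does not involve $c$. The same proof therefore applies when the
ranks tend to infinity and the dimension of each weight space stays bounded. The
Virasoro element is then lost, and the limit is a unitary M\"obius vertex
superalgebra. So the large rank limits studied in \cite{GK} always exist along a
subsequence in the strongly local unitary case.

Finally we return to the self-dual SVOAs of \cite{Ho}.

\begin{korollar}\label{shadow}
Let $V$ be a self-dual unitary ``very nice'' rational SVOA of rank $c$. Then the
bounds ii) and iii) of Theorem~\ref{thdim} also hold for its shadow $V'$. The number
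of characters of such $V$ of rank $c$ is at most $e^{C'c^2}$ for a constant $C'$.
\end{korollar}
{\bf Proof:} By \cite{Ho}, equation~(1), we have
$|\chi_{V'}(\tau)|\le|\chi_V(1-1/\tau)|$. Put $\tau=i\beta/2\pi$ and apply ii) for $V$
at $4\pi^2/\beta$. This gives
$$
e^{\beta c/24}\sum_h\dim V'_h\,e^{-\beta h}\le
\exp\Big(\frac{\pi^2c}{6\beta}+\frac{\beta c}{24}+Cc\Big),
$$
which is ii) for $V'$, and iii) follows as before. The character $\chi_V$ is a
polynomial in the characters of $\VF$ and $V_{E_8}$ with $[\frac c8]+1$ coefficients
\cite{Ho}. These are determined by the integers $\dim V_n$ with $2n\le[\frac c8]$, and
by iii) each of them is at most $e^{(C+1)c}$. \qed

\section{Relations to codes and lattices}

The reverse Minkowski theorem for integral lattices follows from the result for
SVOAs, with unspecified constants.

\begin{korollar}
A positive definite integral lattice $L$ of rank $r$ has at most
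$\big(C(1+2r/k)\big)^{2k}$ vectors of norm $k$.
\end{korollar}
{\bf Proof:} The lattice SVOA $V_L$ is unitary of rank $r$, and its even part is
strongly rational. The vectors of norm $k$ in $L$ give linearly independent elements
of $(V_L)_{k/2}$. Now apply Theorem~\ref{thdim}~i). \qed

The explicit bound of \cite{RS2} quoted in the introduction has degree $2k-1$ in
$r$, while the number of vectors of norm $k$ in $\Z^r$ has degree $k$. So the factor
$2$ which separates Theorem~\ref{thdim}~i) from free fermions already appears in that
bound for lattices.

For a self-dual binary code $B$ of length $r$ the exact comparison is elementary.
After a permutation of the coordinates, the words are the pairs $(u,uA)$ with $A$
invertible. The Cauchy--Schwarz inequality then gives
$$\sum_{b\in B}y^{{\rm wt}(b)}\le(1+y^2)^{r/2}\qquad(0\le y\le1),$$
with equality for the sum of repetition codes.

\medskip
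{\it Remarks:\/} The exact analogue for SVOAs would be
$$\sum_n\dim V_n\,q^n\le\prod_{m\ge1}(1+q^{m-1/2})^{2c}\qquad(0<q<1).$$
We expect this to be true but have not proved it. It would imply that $\Z^r$ has the
largest theta function among integral lattices of rank $r$, as suggested in
\cite{RS1}.

\smallskip
The proofs of Theorems~\ref{thkh} and~\ref{thope} use only M\"obius covariance,
locality, the integrality of the weights and the uniqueness of the vacuum. Strong
locality is needed to have bounded local operators. It is conjectured in \cite{CKLW}
to hold for every simple unitary VOA, and then all our results would hold for all
unitary SVOAs of CFT type.

\end{document}
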